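\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\title{{\bf Absolute summability of logarithmic conformal blocks and
Segal's axioms for $C_2$-cofinite vertex operator algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{rema}{Remark}[section]
\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{defi}[rema]{Definition}
\newtheorem{lemma}[rema]{Lemma}
\newtheorem{corol}[rema]{Corollary}
\newtheorem{assum}[rema]{Assumption}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\it Proof}\hspace{2ex}}
\newcommand{\epfv}{\hspace{1em}$\square$\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\tr}{tr}

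\begin{document}
\maketitle

\begin{abstract}
We prove that every module for a $C_2$-cofinite vertex operator
algebra of CFT type has a basis in which all conformal blocks, on all
compact Riemann surfaces with analytically parametrized boundary, have
absolutely summable coordinates. Neither unitarity nor complete
reducibility is assumed. The modules thus have Hilbert space
completions on which logarithmic intertwining operators and their
higher-genus analogues act by trace-class operators, and sewing is
given by composition and trace. We deduce that every strongly rational
vertex operator algebra gives a full conformal field theory in the
sense of Segal.
\end{abstract}

\tableofcontents
\vspace{2em}

In this paper we construct conformal field theories in the sense of
Segal \cite{Se} from vertex operator algebras. The starting point is
the associativity of logarithmic intertwining operators proved by
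Huang, Lepowsky and Zhang \cite{HLZ}. Convergence has a weak meaning
there: one fixes the external vectors, groups the intermediate states
by weight, and sums a series of numbers. For $C_2$-cofinite algebras,
convergence of this kind is now known in every genus, by work of Gui
\cite{G} and of Gui and Zhang \cite{GZ}. Segal's definition requires
complete state spaces, chosen once and for all, on which every surface
acts by a trace-class operator. To construct rational theories in this
sense is the first problem in Huang's list \cite[Problem 2.1]{H4}. The
logarithmic case is part of \cite[Problem 5.3]{H4}.

Segal's axioms have been verified for lattice models \cite{P}, for the
free fermion \cite{T} and for Liouville theory \cite{GKRV}. In each of
these cases a Hilbert space is given in advance. For a general vertex
operator algebra there is no invariant inner product, and the
completions constructed in \cite{H2} treat genus zero. To our
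knowledge, no general construction in all genera has been available.

In Section 1 we construct what we call moderate bases of modules. In
Section 2 we prove our main result, Theorem \ref{main}: in these
bases, every conformal block is absolutely summable. This gives the
chiral theory for every $C_2$-cofinite algebra of CFT type, rational
or logarithmic (Theorem \ref{sewing}). In Section 3 we show that full
correlation functions which are consistent in genus zero and one
extend to a conformal field theory (Theorem \ref{full}). For strongly
rational algebras such functions were constructed by Huang and Kong,
and the result is then unconditional (Corollary \ref{rcft}). For
logarithmic algebras we do not construct these low-genus full
correlation functions. Throughout, Segal's axioms are understood
without the additional reality and positivity conditions of a unitary
theory.

\section{Monomial norms and the existence of moderate bases}

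In this section we measure a vector in a module by the cost of writing
it as a combination of monomials in creation operators. The crucial
result is Theorem \ref{copairing}. It says in particular that the
identity operator on the subspace of level $N$, viewed as a tensor,
can be written at a cost $e^{o(N)}$. This is a quantitative form of
the nondegeneracy of the pairing between a module and its
contragredient, and it will take the place of unitarity.

\begin{assum}\label{assum}
Throughout the paper, $V=\coprod_{n\in\N}V_{(n)}$ is a $C_2$-cofinite
vertex operator algebra of central charge $c$ with $V_{(0)}=\C\one$.
A ``module'' is a grading-restricted generalized module of finite
length for $V^{\otimes l}$, for some $l\ge1$.
\end{assum}

The operator $L(0)$ need not be semisimple. We write
$Y(v,x)=\sum_n v_nx^{-n-1}$ and, for homogeneous $v$,
\[
v[k]=v_{k+\wt v-1}.
\]
For $a\in V$ we denote by $a^i$ the copy of $a$ in the $i$-th factor
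of $V^{\otimes l}$, and we put $L^i(k)=\omega^i[k]$. Thus
$L(k)=\sum_iL^i(k)$.

Every module $W$ has a grading $W=\coprod_{N\in\N}W_N$ by
finite-dimensional subspaces such that $v[k]W_N\subset W_{N-k}$:
subtract from each weight the lowest weight congruent to it modulo
$\Z$. We call $N$ the {\it level}. The contragredient $W'$ and tensor
products over $\C$ are given the induced gradings. A vector is {\it
homogeneous} if it lies in one $W_N$ and in one joint generalized
eigenspace of the operators $L^i(0)$.

Fix $\Delta\ge2$ such that $V=C_2(V)+\coprod_{n\le\Delta}V_{(n)}$, and
fix a homogeneous basis $A$ of $V_{(1)}\oplus\cdots\oplus
V_{(\Delta)}$.

\begin{defi}
{\rm A {\it heavy letter} is a symbol $a^i[k]$ with $a\in A$, and a
{\it light letter} is a symbol $L^i(k)$. The integer $k$ is the {\it
index} of the letter. Its {\it weight} is $\wt a$, or $2$ for a light
letter. A {\it word} is an expression $x_1\cdots x_nw$, where the
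$x_r$ are letters and the {\it base vector} $w$ is homogeneous. A word
has a level and represents a vector, which is $0$ if the level is
negative.}
\end{defi}

We use $C_2$-cofiniteness through the spanning sets of Gaberdiel and
Neitzke \cite{GN}, Buhl \cite{B} and Miyamoto \cite[Lemma 2.4]{M}. The
weak $V$-module generated by a vector $w$ is spanned by the vectors
\[
(b_1)_{n_1}\cdots(b_r)_{n_r}w,\qquad b_j\in A,\quad n_1<\cdots<n_r.
\]
In particular $A$ strongly generates $V$. We apply this to finitely
many generators of a module and to each of the $l$ commuting actions
of $V$. The integers $n_r$ are bounded above, and only finitely many
of these vectors have $n_1$ above a given bound. Hence:

\begin{propo}\label{span}
Let $W$ be a module. For every $J\ge1$ there is $D$ such that, for
$N>D$, the space $W_N$ is spanned by vectors $xw$ with $x$ a heavy
letter of index at most $-J$. Moreover, $\dim W_N\le e^{o(N)}$.
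\end{propo}

Choose $D$ as in this proposition for $J=1$, for both $W$ and $W'$,
and choose homogeneous bases of their subspaces of level at most $D$.
A {\it monomial} is a word whose base vector is one of these basis
vectors and whose letters all have negative index. There are finitely
many monomials of level $N$. Each has at most $N$ letters, and
together they span $W_N$.

\begin{defi}
{\rm Let $p$ be a positive integer. For a word $u$ with $m$ light
letters and $n$ heavy letters, put
\[
\cost_p(u)=p^m\,m!\,(n!)^p.
\]
The {\it monomial norm} $\|w\|_p$ of $w\in W_N$ is the minimum of
$\sum_j|c_j|\cost_p(u_j)$ over all expressions $w=\sum_jc_ju_j$ in
monomials of level $N$.}
\end{defi}

These norms increase with $p$. We give $W_m\otimes W'_n$ the
projective tensor norm and a direct sum of such spaces the sum of the
norms. For $v\in V^{\otimes l}$ let
\[
X_N(v)\in\coprod_{m+n=N}W_m\otimes W'_n
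=\coprod_{m+n=N}{\rm Hom}(W_n,W_m)
\]
be the corresponding part of $Y(v,1)$. Then $X_{2N}(\one)$ is the
identity operator on $W_N$.

\begin{theo}\label{copairing}
For every module $W$, every $p$ and every $v\in V^{\otimes l}$,
\[
\|X_N(v)\|_p\le e^{o(N)}.
\]
\end{theo}
\pf Fix $p$ and $s>0$, and put $t_N(v)=e^{-sN}\|X_N(v)\|_p$. We must
show that this sequence is bounded. For a cutoff $N_*$ and $b\in\N$,
define a seminorm on $V^{\otimes l}$ by
\[
\mu_b(v)=\max_{0\le N\le N_*}(N+1)^b\,t_N(v).
\]
The constants below may depend on everything except $N$ and $N_*$.

Suppose that we compose $X_{N-k}(v)$, where $k\ge1$, on the left with
a letter of index $-k$ or on the right with a letter of index $k$.
This multiplies its norm by at most $pN$ if the letter is light, and
by at most $CN^p$ if it is heavy. On the left this follows from the
definition of the cost. On the right we also use that the transpose of
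$L^i(k)$ is $L^i(-k)$, and that the transpose of $a^i[k]$ is
$(e^{L(1)}(-1)^{L(0)}a)^i[-k]$.

Let $f$ be a rational function whose only pole on the Riemann sphere
is at $1$. Write its expansions for $|x|>1$ and $|x|<1$ as
$\sum_kf^\infty_kx^k$ and $\sum_kf^0_kx^k$. For homogeneous $a\in
V^{\otimes l}$ put
\[
a_fv=\res_y f(1+y)(1+y)^{\wt a-1}Y(a,y)v.
\]
The Jacobi identity gives
\begin{equation}\label{jacobi}
Y(a_fv,1)=\sum_kf^\infty_k\,a[k]Y(v,1)-\sum_kf^0_k\,Y(v,1)a[k].
\end{equation}
We shall use this identity in two ways.

First let $a$ be an element of $A$ in one of the tensor factors, and
let $f(x)=x(x-1)^{-M}$ with $M\ge2$. We write $a\circ_Mv$ for $a_fv$.
For homogeneous $v$, it is the sum of $a_{-M}v$ and vectors of lower
weight. Only negative indices occur in the first sum in
(\ref{jacobi}), only positive ones occur in the second, and the
coefficients grow polynomially. Thus
\[
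t_N(a\circ_Mv)\le CN^p\sum_{k=1}^Nk^Me^{-sk}\,t_{N-k}(v).
\]
Since $N+1\le(k+1)(N-k+1)$, we obtain
\begin{equation}\label{heavy-step}
\mu_0(a\circ_Mv)\le C\mu_p(v).
\end{equation}

Next choose $\eta>0$ so small that
\begin{equation}\label{eta}
2lp\eta\sum_{k\ge1}e^{-sk/2}\le\frac14 .
\end{equation}
By Runge's theorem there is a polynomial $g$ in $(x-1)^{-1}$ such that
\[
|g-1|\le\eta\ \mbox{ for }|x|\ge e^{s/2},\qquad
|g+1|\le\eta\ \mbox{ for }|x|\le e^{-s/2}.
\]
Starting from a better approximation and adding a small polynomial of
degree one, we can also arrange that $g(\infty)=1$ and $g(0)=-1$. Let
$\Theta v=\omega_gv$, where $\omega$ is the conformal vector of
$V^{\otimes l}$. There is an integer $\theta\ge2$ such that $\Theta$
raises weights by at most $\theta$. By (\ref{jacobi}) and Cauchy's
estimates,
\[
Y(\Theta v,1)=\Big(L(0)+\sum_{k\ge1}\alpha_kL(-k)\Big)Y(v,1)
+Y(v,1)\Big(L(0)+\sum_{k\ge1}\beta_kL(k)\Big),
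\]
with $|\alpha_k|,|\beta_k|\le\eta e^{sk/2}$.

The difference between $L(0)$ and the level operator commutes with all
letters. It therefore acts on a monomial through the base vector, and
its norm is bounded independently of the level. It follows that
\[
(N-C)\,t_N(v)\le t_N(\Theta v)
+2lp\eta N\sum_{k=1}^Ne^{-sk/2}\,t_{N-k}(v).
\]
Multiply this by $(N+1)^b$. The ratio $(N+1)/(N-k+1)$ is at most $k+1$
and tends to $1$ as $N\to\infty$. By (\ref{eta}) and dominated
convergence, there is a threshold independent of $N_*$ above which
every $N\le N_*$ satisfies
\[
(N+1)^{b+1}t_N(v)\le2\mu_b(\Theta v)+\tfrac12\mu_{b+1}(v).
\]
The finitely many $N$ below the threshold contribute a constant. Hence
$\mu_{b+1}(v)\le C(1+\mu_b(\Theta v))$, and by iteration
\begin{equation}\label{light-step}
\mu_{p+1}(v)\le C\big(1+\mu_0(\Theta^{p+1}v)\big).
\end{equation}

We now combine the two estimates. Put $M_0=(p+1)\theta$. By
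Proposition \ref{span}, for any sufficiently large $d$, each
homogeneous vector of $V^{\otimes l}$ of weight greater than $d$ is a
combination of vectors $a_{-M}u$ of the same weight, with $a$ as above
and $M\ge M_0$. Let $G$ be the sum of the weight spaces of $V^{\otimes
l}$ of weight at most $d$. For $v\in G$, the components of
$\Theta^{p+1}v$ have weights at most $d+M_0$. Removing the highest
component repeatedly, we write $\Theta^{p+1}v$ as an element of $G$
plus a combination of vectors $a\circ_Mu$ with
\[
M\ge M_0,\qquad \wt a+M-1+\wt u\le d+M_0 .
\]
These inequalities force $u\in G$.

Let $\mu_b$ be the maximum of $\mu_b(v)$ over a basis of $G$. Then
(\ref{heavy-step}) and (\ref{light-step}) give
\[
\mu_{p+1}\le C(1+\mu_p).
\]
Separating the finitely many $N$ with $N+1<2C$, we also have $\mu_p\le
C'+\mu_{p+1}/(2C)$. So $\mu_{p+1}$ is bounded independently of $N_*$.
Since $d$ can be arbitrarily large, the theorem follows. \epfv

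\begin{rema}
{\rm The vectors $a\circ_Mv$ are those of Zhu \cite{Z}, and the
reduction to a finite-dimensional space is modeled on the derivation
of differential equations in \cite{Z} and \cite{H3}. The additional
point here is the balance between two effects. Each use of $\Theta$
gains a factor $N$ and produces a Virasoro operator whose coefficient
is as small as we please. A heavy letter, which costs $N^p$, has to be
produced only once for every $p+1$ uses of $\Theta$. This is why the
two kinds of letters have different costs.}
\end{rema}

\begin{defi}
{\rm A homogeneous basis $\{e_\alpha\}$ of $W$, with dual basis
$\{e^\alpha\}$ of $W'$, is {\it moderate} if for every $p$
\[
\max_{\lev e_\alpha=N}\big(\|e_\alpha\|_p+\|e^\alpha\|_p\big)\le e^{o(N)}.
\]}
\end{defi}

\begin{corol}\label{bases}
Every module has a moderate basis.
\end{corol}
\pf By Theorem \ref{copairing}, we can let $p_N$ tend to infinity so
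slowly that $\|X_{2N}(\one)\|_{p_N}\le e^{o(N)}$. By Auerbach's lemma,
$(W_N,\|\cdot\|_{p_N})$ has a basis of unit vectors $e_\alpha$ whose
coordinate functionals $e^\alpha$ have dual norm $1$. Since monomials
are homogeneous, the norm is the sum of its restrictions to the joint
generalized eigenspaces, so we can take this basis homogeneous.
Finally, $e^\alpha=(e^\alpha\otimes1)X_{2N}(\one)$, and therefore
$\|e^\alpha\|_{p_N}\le\|X_{2N}(\one)\|_{p_N}$. \epfv

\section{The absolute summability of conformal blocks and the sewing
of trace-class operators}

We now show that conformal blocks are bounded in the monomial norms.
For heavy letters a crude estimate is enough. For light letters we
have to lose essentially no more than one factor $N$ for each letter,
since this is all that their cost allows. We then combine the result
with Corollary \ref{bases}.

A {\it pointed surface of radius $R$} is a compact Riemann surface
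$X$, possibly disconnected, with points $P_1,\dots,P_l$ and
coordinates $z_i$ vanishing at $P_i$. We require that each component
contain one of the points and that the $z_i$ map pairwise disjoint
neighborhoods biholomorphically onto $\{|z|<R\}$. If $R>1$, removing
the discs $\{|z_i|<1\}$ gives a compact Riemann surface $\Sigma$ with
analytically parametrized boundary, or {\it rigged surface}. Every
rigged surface without closed components arises in this way.

We recall the definition of conformal blocks from \cite{FB} and
\cite{GZ}. The operators $L(k)$, $k\ge0$, define an action of the
changes of coordinates on $V$, and hence a bundle $\mathcal V$ on $X$
with fiber $V$. It is a union of holomorphic bundles of finite rank,
and each local coordinate trivializes it. Let $W$ be a $V^{\otimes
l}$-module. A meromorphic section of $\mathcal V\otimes\Omega_X$ with
poles only at the points $P_i$, and with expansions $v_i(z_i)\,dz_i$
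there, acts on $W$ as
\[
\sum_i\res_zY(v_i(z)^i,z).
\]
A {\it conformal block} is a linear functional on $W$ that vanishes on
the images of all these operators. For a rigged surface we denote the
space of blocks by $\mathcal B(\Sigma;W)$.

A logarithmic intertwining operator evaluated at a point gives a block
on a sphere with three points. The pairing $W\otimes W'\to\C$ is a
block on a union of $l$ spheres, each with the coordinates $x$ and
$1/x$; here $R=1$.

In the next three statements, $\phi$ is a block for $W$ on a pointed
surface of radius $R$. We regard the identity operator as having index
$0$.

\begin{lemma}\label{ward}
There is an integer $K\ge1$ with the following property. Let
$0<\rho<R$. For each letter $x$ of index $-j\le-K$ there is an
identity
\begin{equation}\label{ward-eq}
\phi\circ x=\sum_yc_y\,\phi\circ y,\qquad |c_y|\le C\rho^{-j-k}.
\end{equation}
Here $k$ is the index of $y$, and $C$ is independent of $x$. The sum
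runs over the identity and over the letters of the same kind as $x$
that have index $k>-K$ and weight at most that of $x$.
\end{lemma}
\pf Let $x=a^i[-j]$. Put $U=\coprod_{n\le\wt a}V_{(n)}$ if $x$ is
heavy, and $U=\C\one+\C\omega$ if $x$ is light. This space is stable
under the $L(k)$ with $k\ge0$, so it defines a subbundle $\mathcal U$
of $\mathcal V$. Choose $k_0\ge 1$ such that
\[
\mathcal E=\mathcal U\otimes\Omega_X\big(k_0(P_1+\cdots+P_l)\big)
\]
has $H^1(X,\mathcal E)=0$ for each of the finitely many $U$. Put
$K=k_0+\Delta$.

Cover $X$ by the discs $\{|z_h|<R\}$ and the complement of the discs
$\{|z_h|\le\rho\}$. Every section of $\mathcal E$ on the annuli
$\{\rho<|z_h|<R\}$ has the form $(\sigma-\sigma_h)_h$, with $\sigma$
defined on the complement and $\sigma_h$ on the $h$-th disc. Consider
the section equal to $az_i^{\wt a-1-j}dz_i$ on the $i$-th annulus and
to $0$ on the others. It is $O(\rho^{-j})$ on compact sets. By the
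open mapping theorem for Fr\'echet spaces, we can choose the
$\sigma_h$ to be $O(\rho^{-j})$ on the circles $|z_h|=\rho$. The
coefficient of $z_h^n$ in $\sigma_h$ is then $O(\rho^{-j-n})$, and it
vanishes for $n<-k_0$. The section $\sigma$ extends meromorphically to
$X$, and its action on $W$ gives (\ref{ward-eq}). \epfv

\begin{lemma}\label{crude}
Let $0<\rho<R$. There is a positive integer $C_1$, and for each
homogeneous $w$ there is a constant $C_w$, such that
\[
|\phi(x_1\cdots x_nw)|\le\rho^{-N}(H+n+2)^{C_1n+C_w}
\]
whenever the letters are heavy, the word has level $N$, and $w$ and
all the words $x_r\cdots x_nw$ have level at most $H$.
\end{lemma}
\pf We call $H$ a {\it height} of the word. Take $D$ from Proposition
\ref{span} for $J=K\Delta+1$. Suppose first that $w$ belongs to a
fixed homogeneous basis of $\coprod_{N\le D+K}W_N$, and put
\[
P=K\sum_r\wt x_r+\lev w.
\]
We claim that, unless $n=0$ and $\lev w\le D$, the number
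$\rho^N\phi(x_1\cdots x_nw)$ is a linear combination of numbers of the
same form with smaller $P$ and with height $H+C$. We claim also that
the absolute values of the coefficients add up to at most $(H+P+2)^C$.

If $\lev w>D$, we rewrite $w$ by Proposition \ref{span}. This changes
$P$ by at most $K\Delta-J<0$. If $\lev w\le D$ and $x_n$ has index
greater than $-K$, we expand $x_nw$ in the fixed basis. This raises
the level of the base vector by at most $K-1$ and removes a letter, so
again $P$ decreases. Only finitely many coefficients occur in these
two operations.

In the remaining case $x_n$ has index at most $-K$. We commute $x_n$
to the far left and apply (\ref{ward-eq}). We then commute each
resulting letter $y$ to the far right and absorb it into $w$ as above.
Replacing $x_n$ by $y$ lowers the level by $j+k$, which exactly
accounts for the factor $\rho^{-j-k}$. At most $C(H+1)$ letters $y$
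contribute, and none of these moves increases the height.

It remains to rewrite the commutators. For letters in the same tensor
factor,
\[
[a[k],b[k']]=\sum_{i\ge0}\binom{k+\wt a-1}{i}(a_ib)[k+k'],
\]
and only $|k|,|k'|\le C(H+1)$ occur. Each of the finitely many vectors
$a_ib$ is a combination of vectors $(b_1)_{-n_1}\cdots
(b_r)_{-n_r}\one$ with $b_h\in A$, $n_h\ge1$ and
\[
\sum_h\wt b_h\le\wt a+\wt b-1.
\]
Its modes are therefore normally ordered sums of products of at most
$2\Delta$ heavy letters, with coefficients polynomial in the indices.
In a normally ordered product, each operator that acts first raises
the level by less than $\Delta$, and each of the others raises the
level. The nonzero terms thus have height $H+C$, and their number and
coefficients are bounded by a power of $H+2$. They all have smaller
$P$. Since $n\le P$, the claim follows.

After at most $P$ steps we reach finitely many values of $\phi$. As
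$P\le K\Delta n+D+K$, this proves the estimate for $w$ in the fixed
basis. Any other homogeneous $w$ is a finite combination of words in
at most $\lev w\le H$ heavy letters of negative index applied to these
basis vectors. The general case follows after doubling $C_1$. \epfv

\begin{propo}\label{bound}
Let $W=W^1\otimes\cdots\otimes W^s$, where each $W^h$ is a module for
a tensor power of $V$. For every $\rho<R$ there are $p$ and $C$ such
that
\[
|\phi(w_1\otimes\cdots\otimes w_s)|\le C\rho^{-N}\prod_h\|w_h\|_p
\]
for all $w_h\in W^h_{N_h}$, where $N=N_1+\cdots+N_s$.
\end{propo}
\pf A tensor product of monomials $u_h$ is a word $u$ whose letters
have negative index and whose base vector belongs to a finite set.
Estimating multinomial coefficients by powers of $s$, we get
$\cost_p(u)\le C_p\prod_h\cost_{sp+1}(u_h)$. It therefore suffices to
find $p$ such that
\begin{equation}\label{goal}
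|\phi(u)|\le C\rho^{-N}\cost_p(u)
\end{equation}
for all such words $u$ of level $N\ge1$.

Choose $\rho<\rho_1<\rho_2<R$. We use Lemma \ref{crude} with $\rho_1$
and Lemma \ref{ward} with $\rho_2$. Take $D$ from Proposition
\ref{span} for $J=C_1K$, so large that our base vectors have level at
most $D$. Extend them to a homogeneous basis of $\coprod_{h\le D}W_h$.

Call a word {\it admissible} if its base vector $w$ belongs to this
basis, if it has at most $N$ letters, and if their indices $k_r$
satisfy
\[
\lev w+\sum_r\max(-k_r,0)\le N.
\]
The word $u$ is admissible. An admissible word of nonnegative level
has height $N$ and satisfies $\sum_r|k_r|\le2N$. Put $Q=2N+2$. For an
admissible word $v$ with base vector $w$ and $n$ heavy letters, put
\[
\nu(v)=\rho_1^{-\lev v}\,Q^{C_1n+(\lev w)/K}.
\]
If $v$ has no light letters, Lemma \ref{crude} gives $|\phi(v)|\le
Q^C\nu(v)$.

Suppose that $v$ has nonnegative level and $m\ge1$ light letters. We
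claim that $\phi(v)=\sum_jc_j\phi(v_j)$, where the $v_j$ are
admissible words with fewer light letters and
\begin{equation}\label{elimination}
\sum_j|c_j|\,\nu(v_j)\le CN\Big(\frac{3N}{m}\Big)^{C}\nu(v).
\end{equation}
Choose a light letter whose index $k$ has the {\it least} absolute
value, so that $|k|\le2N/m$. If $k\le-K$, commute this letter to the
far left and apply (\ref{ward-eq}). Then commute it, or each letter
replacing it, to the far right, and let it act on the base vector. If
the result has level greater than $D$, rewrite it once by Proposition
\ref{span}. Since $J\ge K$, this brings the level of the base vector
back to at most $D$. All the resulting words are admissible and have
fewer light letters.

To estimate the coefficients, we use
\[
[L(k),a[k']]=\big((\wt a-1)k-k'\big)a[k+k']
+\sum_{i\ge1}\binom{k+1}{i+1}(L(i)a)[k+k'].
\]
Thus the commutator of $L(k)$ with a letter of index $k'$ is a
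combination of letters of the same kind and of the identity, all of
index $k+k'$. The coefficients are at most $C(1+|k|)^C(1+|k'|)$. The
sum of $1+|k'|$ over the letters of $v$ is at most $3N$. So the
commutators with the chosen letter satisfy (\ref{elimination}).

A letter of index $h>-K$ that replaces the chosen one comes with the
factor $C(\rho_1/\rho_2)^{|k|+h}$, relative to $\nu(v)$. This factor
is summable against $(1+|h|)^C$. Hence the commutators with these
letters contribute at most $CN\nu(v)$ in all. Finally, the action on
the base vector raises its level by less than $K$, which multiplies
$\nu$ by at most $Q$. The subsequent rewriting multiplies $\nu$ by at
most $Q^{C_1-J/K}=1$. Only finitely many coefficients occur in these
last two operations. This proves (\ref{elimination}).

Let $u$ have $m$ light and $n$ heavy letters. Repeated use of
(\ref{elimination}) gives
\[
|\phi(u)|\le\rho_1^{-N}Q^{C_1n+C}\,C_2^m\,m!\,
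\Big(\frac{N^m}{m!}\Big)^{C_3},
\]
with constants independent of $u$. Since $t^j/j!\le e^t$ for $t\ge0$,
we conclude that
\[
\frac{|\phi(u)|}{\cost_p(u)}\le\rho_1^{-N}Q^C
\exp\Big(C_3(C_2/p)^{1/C_3}N+p\,Q^{C_1/p}\Big).
\]
For large $p$ this implies (\ref{goal}). \epfv

\begin{rema}\label{families}
{\rm These estimates are locally uniform in holomorphic families of
pointed surfaces of radius $R$ and of blocks on them. Indeed, by
Grauert's direct image theorem, $H^1(\mathcal E)$ vanishes on the
total space over a small polydisc. The proof of Lemma \ref{ward}
applies on this total space and gives constants uniform on a smaller
polydisc. The other two proofs use only these constants and finitely
many values of $\phi$.}
\end{rema}

Given a moderate basis of $W$, let $H_W$ be the Hilbert space having
it as an orthonormal basis. We use the dual basis for $W'$, so that
$H_{W'}$ is the dual of $H_W$. The following is our main result.

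\begin{theo}\label{main}
Under Assumption \ref{assum}, every module has a moderate basis. Let
$W^1,\dots,W^s$ be modules with moderate bases, and let $\phi$ be a
conformal block for $W^1\otimes\cdots\otimes W^s$ on a pointed surface
of radius $R$, of any genus. Then for every $\rho<R$ there is $C$ such
that
\begin{equation}\label{main-eq}
|\phi(e_{\alpha_1}\otimes\cdots\otimes e_{\alpha_s})|
\le C\rho^{-(\lev e_{\alpha_1}+\cdots+\lev e_{\alpha_s})}.
\end{equation}
In particular, for a block on a rigged surface,
\[
\|\phi\|_1=\sum_{\alpha_1,\dots,\alpha_s}
|\phi(e_{\alpha_1}\otimes\cdots\otimes e_{\alpha_s})|<\infty,
\]
and for $0\le r\le s$ the block defines a trace-class operator
\[
H_{W^1}\otimes\cdots\otimes H_{W^r}\longrightarrow
H_{(W^{r+1})'}\otimes\cdots\otimes H_{(W^s)'}.
\]
A holomorphic family of blocks on rigged surfaces is holomorphic for
the norm $\|\cdot\|_1$, and hence for the trace norm.
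\end{theo}
\pf The first assertion is Corollary \ref{bases}. The estimate
(\ref{main-eq}) follows from Proposition \ref{bound}, applied with a
number between $\rho$ and $R$. For a rigged surface we can take
$\rho>1$, and there are only $e^{o(N)}$ terms of total level $N$. The
trace norm of a matrix is at most the sum of the absolute values of
its entries. The last assertion follows from Remark \ref{families}.
\epfv

Let $W^{\rm an}\subset H_W$ consist of the vectors whose coordinates
decay exponentially with the level. The next result shows that this
space is canonical, and that our construction agrees with the usual
one in the unitary case.

\begin{corol}\label{canonical}
\begin{enumerate}
\item The transition matrices between two moderate bases have entries
at most $e^{o(N)}$ at level $N$. Thus $W^{\rm an}$ does not depend on
the basis.
\item If $W$ has a nondegenerate invariant bilinear form which is
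symmetric or skew-symmetric, then it has a moderate basis which is,
respectively, orthonormal or symplectic for this form.
\item If $V$ is unitary and $W$ is a unitary $V$-module, then every
homogeneous orthonormal basis of $W$ is moderate.
\end{enumerate}
\end{corol}
\pf Part 1 is (\ref{main-eq}) for the pairing of $W$ with $W'$.
Conversely, a change of homogeneous basis preserves moderateness if
its matrices and their inverses have entries at most $e^{o(N)}$.

For Part 2, start with any moderate basis. The form and its inverse
are blocks of radius $1$. So the singular values of the form at level
$N$, and their inverses, are at most $e^{o(N)}$. A unitary change of
basis in each joint generalized eigenspace brings the form to diagonal
or skew block-diagonal shape, with the singular values as entries. Now
rescale the basis vectors.

For Part 3, let $\vartheta$ be the antilinear involution of $V$. The
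inner product defines an antilinear bijection $j:W\to W'$ with $j\circ
v[k]=(\vartheta v)[k]\circ j$. Since $\vartheta$ fixes $\omega$ and
preserves the span of $A$, we have $\|jw\|_p\le C_p\|w\|_{p+1}$, and
likewise for $j^{-1}$. By Proposition \ref{bound} for the pairing, the
Gram matrices of a moderate basis and their inverses have entries at
most $e^{o(N)}$. The assertion follows. \epfv

We turn to sewing. Let $\phi\in\mathcal B(\Sigma;M\otimes W\otimes
W')$, where the $V^{\otimes r}$-modules $W$ and $W'$ are attached to
boundary circles with coordinates $z_1,\dots,z_r$ and
$z'_1,\dots,z'_r$. Let $\check\Sigma$ be obtained from $\Sigma$ by the
identifications $z_iz'_i=1$. The surface $\Sigma$ may be disconnected,
so this includes both the gluing of two surfaces and self-gluing.

\begin{theo}\label{sewing}
In moderate bases, the series
\begin{equation}\label{contraction}
\check\phi(w)=\sum_\alpha\phi(w\otimes e_\alpha\otimes e^\alpha),
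\qquad w\in M,
\end{equation}
converges absolutely, and $\|\check\phi\|_1\le\|\phi\|_1$. If
$\check\Sigma$ has no closed component, then
$\check\phi\in\mathcal B(\check\Sigma;M)$. Thus the sewing of blocks
is given by composition and partial trace of the trace-class operators
of Theorem \ref{main}, and any number of sewings can be performed in
any order.
\end{theo}
\pf Only the assertion that $\check\phi$ is a block needs proof. By
Theorem \ref{copairing}, and Proposition \ref{bound} for the pairing,
we have in any module
\begin{equation}\label{modes}
|\langle e^\beta,Y(v,1)e_\alpha\rangle|\le
e^{o(\lev e_\alpha+\lev e_\beta)}
\end{equation}
for each fixed $v$. Let $v(z)$ be holomorphic near $|z|=1$, with
values in a finite-dimensional subspace of $V$. By (\ref{modes}), the
operator
\[
\frac1{2\pi\sqrt{-1}}\oint Y(v(z)^i,z)\,dz
\]
preserves the space of vectors with exponentially decaying
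coordinates. Its value on such a vector depends continuously on
$v(z)$, for uniform convergence on a fixed annulus.

By Runge's theorem, a holomorphic section of a finite-rank part of
$\mathcal V\otimes\Omega_X$ near $\Sigma$ is a limit, uniformly near
$\Sigma$, of meromorphic sections with poles only at the $P_i$. Hence
the identity defining a block holds for all such sections, with
residues replaced by integrals over the boundary circles.

Apply this to the pullback to $\Sigma$ of a section on $\check\Sigma$,
and then contract as in (\ref{contraction}). The transition function
of $\mathcal V$ for $z'=1/z$ is $e^{zL(1)}(-z^{-2})^{L(0)}$. This is
the operator occurring in the definition of the contragredient module.
So the two operators attached to a sewn circle are transposes of each
other up to a minus sign. Their contributions cancel, because all the
sums converge absolutely. What remains is the identity required of
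$\check\phi$. \epfv

For closed components one uses propagation of vacua \cite{FB}: if a
point labeled by $V$ is added to a pointed surface, then evaluation at
$\one$ is an isomorphism between the two spaces of blocks. Blocks on a
closed component are defined by adding such points. They give numbers
when evaluated at $\one$.

Spaces of blocks are finite-dimensional, as the proof of Lemma
\ref{crude} also shows. If $V$ is rational, they form holomorphic
vector bundles, and sewing along one circle gives an isomorphism
\begin{equation}\label{factorization}
\bigoplus_S\mathcal B(\Sigma;M\otimes S\otimes S')
\longrightarrow\mathcal B(\check\Sigma;M),
\end{equation}
where $S$ runs over the irreducible $V$-modules. These results are due
to Damiolini, Gibney and Tarasca \cite{DGT} and to Gui \cite{G}. They
provide the modular functor in Segal's definition of a weakly
conformal field theory. Theorems \ref{main} and \ref{sewing}, with
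Corollary \ref{canonical} for the self-dual labels, provide the
Hilbert spaces and the operators. Hence:

\begin{corol}
If $V$ is rational, its conformal blocks and the Hilbert spaces $H_S$
form a weakly conformal field theory in the sense of \cite{Se}.
\end{corol}

\begin{rema}
{\rm Here we compare these results with the earlier convergence
theorems. Those of \cite{G} and \cite{GZ} concern (\ref{contraction})
for a fixed $w$, after the terms of each level have been added
together. They do not bound the individual terms, and we have not used
them in proving Theorems \ref{main} and \ref{sewing}.

One consequence of the stronger statement is an estimate uniform in
the genus. Any block obtained by sewing $n$ blocks from a fixed finite
list satisfies $\|\phi\|_1\le C^n$, whatever the pattern of sewing.

For another, let $\mathcal Y$ be a logarithmic intertwining operator
of type $\binom{W^3}{W^1\,W^2}$, and let $r_1+r_2<|z|<r_3-r_1$ with
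$r_i>0$. Then
\[
w_1\otimes w_2\mapsto
r_3^{-L(0)}\mathcal Y(r_1^{L(0)}w_1,z)\,r_2^{L(0)}w_2
\]
extends to a trace-class operator $H_{W^1}\otimes H_{W^2}\to H_{W^3}$.
After such rescalings, the associativity identity of \cite{HLZ} is an
equality between two composites of trace-class operators.}
\end{rema}

\section{The full conformal field theories}

We now combine two chiral halves. The principle that consistency on
the four-holed sphere and the one-holed torus implies consistency on
all surfaces is due to Sonoda \cite{So} and to Moore and Seiberg
\cite{MS}. Its use involves rearranging and differentiating infinite
contractions of tensors, which Section 2 now permits. In this section
$c$ is real.

We first recall the changes of coordinates \cite{H1}, \cite{FB}. A
germ $g$ of a biholomorphic map fixing $0$, with a choice of $\log
g'(0)$, acts on a $V$-module by an operator $U(g)$. We have $U(f\circ
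g)=U(f)U(g)$, and $U(g)=r^{L(0)}$ for $g(z)=rz$. For a family $g_s$,
\begin{equation}\label{dU}
\frac d{ds}U(g_s)=U(g_s)\sum_k\eta_kL(k),\qquad\mbox{where}\quad
\frac{\partial_sg_s}{\partial_zg_s}=\sum_k\eta_kz^{k+1}.
\end{equation}
If an old local coordinate is $g(z)$ in terms of a new one $z$, then
composition with $U(g)$ carries blocks for the old coordinate to
blocks for the new one.

Let $F$ be a $V\otimes V$-module, with Virasoro operators $L(k)$ and
$\bar L(k)$ for the two factors. Assume that $L(0)-\bar L(0)$ is
semisimple with integer eigenvalues. A {\it correlator} on a surface
$X$ with $l$ points is a block for $F^{\otimes l}$ on $X\sqcup\bar X$.
Here the $i$-th copy of $F$ is attached to the two copies of $P_i$,
with coordinates $z_i$ and $\bar z_i$. A change of coordinates acts on
$F$ through $g$ on the first factor and the conjugate germ on the
second. By our assumption this action does not depend on the
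logarithm. So a correlator given in one system of coordinates is
defined in all of them.

Let $\Phi$ be a correlator on the sphere with the points $0,1,\infty$,
and let $(\cdot,\cdot)$ be a nondegenerate symmetric invariant
bilinear form on $F$. We write $(w',\mathbb Y(u;z)w)$ for the value of
$\Phi$ transported to the points $0,z,\infty$ with the coordinates
$x$, $x-z$, $1/x$.

\begin{defi}\label{ffa}
{\rm We call these data a {\it modular invariant full field algebra}
if the following conditions hold.
\begin{enumerate}
\item $\Phi$ is invariant under the M\"obius transformations permuting
$0,1,\infty$, combined with the corresponding permutations of
$F^{\otimes3}$.
\item There is a vector $\one\in F$, annihilated by $v_n$ for $v\in
V\otimes V$ and $n\ge0$, such that $\mathbb Y(\one;z)$ is the
identity.
\item For $|z_1|>|z_2|>|z_1-z_2|>0$,
\[
(w',\mathbb Y(u_1;z_1)\mathbb Y(u_2;z_2)w)
=(w',\mathbb Y(\mathbb Y(u_1;z_1-z_2)u_2;z_2)w).
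\]
\item For ${\rm Im}\,\tau>0$ and $q=e^{2\pi i\tau}$, consider the
correlator on $\C/(\Z+\tau\Z)$ at the point $0$ which is given in the
coordinate $e^{2\pi iz}-1$ by
\[
u\mapsto\tr_F\mathbb Y(u;1)\,q^{L(0)-c/24}\,\bar q^{\bar L(0)-c/24}.
\]
The map $z\mapsto z/\tau$ identifies it with the correlator for
$-1/\tau$.
\end{enumerate}}
\end{defi}

Suppose that $V$ is {\it strongly rational}, that is, also simple,
self-contragredient and rational. Then $c$ is a rational number. Huang
and Kong construct a conformal full field algebra with a nondegenerate
invariant bilinear form on
\begin{equation}\label{diagonal}
F=\bigoplus_SS\otimes S'
\end{equation}
in \cite{HK1}, and they prove its modular invariance in \cite{HK2}.
Conditions 2, 3 and 4 are their identity property, associativity and
modular invariance. Condition 1 expresses skew-symmetry and the
invariance of the form, which give the transformations $1-x$ and
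$1/x$. Definition \ref{ffa} also allows logarithmic $F$.

We need a line to carry the conformal anomaly. In place of a power of
the determinant line, it is convenient to use the vertex operator
algebra $E$ of the $E_8$ root lattice. It is strongly rational of
central charge $8$ and is its own only irreducible module. For a
rigged surface $\Sigma$, possibly closed, let $\lambda(\Sigma)$ be the
space of blocks of $E$ with every boundary circle labeled by $E$. By
(\ref{factorization}) this is a line, and sewing gives isomorphisms
$\lambda(\Sigma)\to\lambda(\check\Sigma)$, written
$\zeta\mapsto\check\zeta$. The three-point block given by the vertex
operator map of $E$ satisfies the chiral analogues of Conditions 1--4.
For Condition 4 this follows from Zhu's theorem \cite{Z}.

Let $\Sigma$ be connected with nonempty boundary. A {\it presentation}
$\pi$ of $\Sigma$ consists of finitely many disjoint closed coordinate
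discs in its interior, called {\it extra discs}, and of disjoint
analytically parametrized curves cutting the complement of these discs
into pairs of pants. Capping a pair of pants gives a sphere with three
points and coordinates. By Condition 1, $\Phi$ defines a correlator on
it. We contract these correlators along the curves, using the bilinear
form, and insert $\one$ at the extra discs. By Theorem \ref{sewing}
the result is an absolutely summable correlator $Z_\pi$ on $\Sigma$.
The same construction for $E$ gives a nonzero element
$\zeta_\pi\in\lambda(\Sigma)$.

We say that two presentations $\pi$ and $\pi'$ are {\it equivalent}
if, for some $t\in\C^\times$,
\[
\zeta_{\pi'}=t\,\zeta_\pi,\qquad Z_{\pi'}=|t|^{c/4}Z_\pi .
\]
A {\it motion} of a curve in a fixed Riemann surface $S$ is a family
of embeddings $\gamma_s:\{|z|=1\}\to S$, $0\le s\le1$, which is real
analytic in $(s,z)$.

\begin{lemma}\label{motion}
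Let $\Sigma_s\subset S$ be rigged surfaces with presentations $\pi_s$
and $\pi'_s$. Suppose that their boundary curves and cutting curves
vary by motions and that the extra discs are fixed. If $\pi_s$ and
$\pi'_s$ are equivalent for one $s$, then they are equivalent for all
$s$.
\end{lemma}
\pf For a vector field $\eta=\sum_k\eta_kz^{k+1}\partial_z$
holomorphic near $|z|=1$, put
\[
T(\eta)=\sum_k\big(\eta_kL(k)+\bar\eta_k\bar L(k)\big)\ \mbox{ on }F,
\qquad T(\eta)=\sum_k\eta_kL(k)\ \mbox{ on }E.
\]
By (\ref{modes}) these operators preserve exponential decay. The {\it
velocity} of a motion is the vector field
$\eta_\gamma=(\partial_s\gamma_s/\partial_z\gamma_s)\,\partial_z$.

Consider one pair of pants $B_s$ of $\pi_s$, and let $y_s$ be the
uniformization of its capped surface sending the three points to
$0,1,\infty$. Locally in $s$ the motions extend to complex $s$, and a
holomorphic family of spheres with three points is trivial. So $y_s$
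is real analytic in $s$. By Theorem \ref{main}, the correlator
$\Phi_s$ of $B_s$ is real analytic in $s$ for the norm $\|\cdot\|_1$.

On a boundary curve $\gamma$ of $B_s$, the change of coordinates $g_s$
is $y_s\circ\gamma_s$ followed by a fixed M\"obius transformation. The
vector field in (\ref{dU}) is therefore $\eta_\gamma+\gamma_s^*\xi$,
where $\xi=(dy_s)^{-1}\partial_sy_s$ is a holomorphic vector field
near $B_s$. As in the proof of Theorem \ref{sewing}, the identity
defining a block applies to $\xi$. With the transformation law of the
Virasoro field, it gives
\[
\Phi_s\circ\sum_\gamma T(\gamma_s^*\xi)
=2c\,{\rm Re}(\kappa_B)\,\Phi_s,\qquad
\kappa_B=\frac1{12}\sum_\gamma\frac1{2\pi i}
\oint\{g_s;z\}\,(\gamma_s^*\xi)(z)\,dz,
\]
where $\{g;z\}$ is the Schwarzian derivative. For $E$ the same formula
holds with the scalar $8\kappa_B$.

Now differentiate the contraction defining $Z_{\pi_s}$. The
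coordinates on the two sides of a cutting curve are $z$ and $1/z$. So
its velocity contributes $L(k)$ on one side and $-L(-k)$ on the other,
and similarly for $\bar L(k)$. These terms cancel by the invariance of
the form and absolute convergence. With $\kappa=\sum_B\kappa_B$, we
are left with
\[
\frac d{ds}Z_{\pi_s}=Z_{\pi_s}\circ T_s+2c\,{\rm Re}(\kappa)Z_{\pi_s},
\qquad
\frac d{ds}\zeta_{\pi_s}=\zeta_{\pi_s}\circ T_s+8\kappa\,\zeta_{\pi_s}.
\]
Here $T_s$ is the sum of the $T(\eta_\gamma)$ over the boundary curves
of $\Sigma_s$. The same equations hold for $\pi'_s$, with the same
$T_s$ and another function $\kappa'$.

A real analytic solution of $f'=f\circ T_s$ with values in the
absolutely summable tensors is determined by one value. Indeed, if $f$
vanishes to order $j\ge1$ at $s_0$, then
$f'(s)(w)=f(s)(T_sw)=O(|s-s_0|^j)$ for every basis vector $w$, so $f$
vanishes to order $j+1$. Consequently, equivalence at $s_0$ with the
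scalar $t$ implies equivalence at $s$ with the scalar
$t\exp\big(8\int_{s_0}^s(\kappa'-\kappa)\big)$. \epfv

\begin{propo}\label{independent}
All presentations of $\Sigma$ are equivalent.
\end{propo}
\pf A smooth isotopy between systems of analytic curves can be
replaced by a finite chain of motions. To see this, approximate the
curves at finitely many close times by analytic ones, and interpolate
along the geodesics of a real analytic metric. Reversing a
parametrization by $z\mapsto1/z$ changes nothing. So by Lemma
\ref{motion}, presentations with the same extra discs and isotopic
cutting curves are equivalent.

By the theorem of Hatcher and Thurston \cite{HT}, \cite{Ha}, any two
decompositions into pairs of pants are related by isotopies and by two
kinds of moves. One replaces a curve in a four-holed sphere by a curve
meeting it twice. The other replaces a curve in a one-holed torus by a
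curve meeting it once. By Theorem \ref{sewing}, it suffices to prove
equivalence on these subsurfaces.

In the first case, cap the subsurface to a sphere. An isotopy of the
sphere carries the boundary curves to small round circles about $0$,
$z_2$, $z_1$ and $\infty$, with $z_1,z_2$ as in Condition 3. We can
choose it to carry the two cutting curves to a round circle about $0$
enclosing $z_2$ and a round circle about $z_2$ enclosing $z_1$. In
this position the two contractions are the two sides of Condition 3.
So the presentations are equivalent there with $t=1$, and Lemma
\ref{motion} applies.

In the second case, cap the subsurface to a torus $\C/(\Z+\tau\Z)$,
choosing the periods so that the two curves have the classes $1$ and
$\tau$. An isotopy makes them straight and makes the boundary a small
circle about $0$. The two contractions are then the traces in
Condition 4, without the powers $-c/24$. With $q'=e^{-2\pi i/\tau}$,
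they differ by $t=(q'/q)^{1/3}$ for $E$ and by $|q'/q|^{c/12}=
|t|^{c/4}$ for $F$. Again Lemma \ref{motion} applies. Thus
presentations with the same extra discs are equivalent.

Next let $D$ be a coordinate disc disjoint from the extra discs of
$\pi$. We show that $\pi$ is equivalent to a presentation having $D$
as a further extra disc. After an isotopy of the cutting curves, $D$
lies in one pair of pants $B$, which we cap to a sphere. Choose a
global coordinate $x$ with $D\subset\{r<|x|<1\}$. By an isotopy fixing
$D$, move one boundary curve of $B$ to $|x|=r$, with coordinate $x/r$,
and move the other two into $|x|>1$. Now cut along $|x|=1$. By
Condition 2, the annulus with $\one$ inserted at $D$ contributes
$r^{L(0)+\bar L(0)}$, which is just the change of coordinate from $x$
to $x/r$. The same holds for $E$. So the two presentations of $B$ are
equivalent in this position, and by Lemma \ref{motion} they remain
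equivalent when we move the curves back.

Finally, given any two presentations, choose a third whose extra discs
lie so near the boundary that they miss those of the first two. By
adding extra discs we see that each of the first two is equivalent to
the third. \epfv

By Corollary \ref{canonical}, $F$ has a moderate basis which is
orthonormal for its bilinear form. Let $H$ be the corresponding
Hilbert space. The form extends to $H$ and identifies it isometrically
with its dual. We can thus regard correlators as tensors over $H$.

\begin{theo}\label{full}
Let $V$ satisfy Assumption \ref{assum}, with $c$ real, and let $F$ be
a modular invariant full field algebra. To every rigged surface
$\Sigma$, with $l\ge0$ boundary circles, and every nonzero
$\zeta\in\lambda(\Sigma)$ one can assign a tensor
\[
Z(\Sigma,\zeta)\in H^{\otimes l},\qquad\mbox{with}\quad
Z(\Sigma,t\zeta)=|t|^{c/4}Z(\Sigma,\zeta),
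\]
so that the following properties hold.
\begin{enumerate}
\item The coordinates of $Z(\Sigma,\zeta)$ are absolutely summable.
In particular it defines a trace-class operator for every division of
the boundary into incoming and outgoing circles.
\item $Z$ is invariant under isomorphisms and multiplicative under
disjoint unions.
\item If $\check\Sigma$ is obtained by sewing two boundary circles of
$\Sigma$, then $Z(\check\Sigma,\check\zeta)$ is the corresponding
contraction of $Z(\Sigma,\zeta)$.
\item $Z$ is real analytic in holomorphic families of pairs
$(\Sigma,\zeta)$.
\item With $\zeta$ the corresponding block of $E$, the unit disc gives
$\one$, the standard annulus with parameter $q$ gives $q^{L(0)}\bar
q^{\bar L(0)}$, and each pair of pants gives $\Phi$.
\end{enumerate}
That is, $(H,Z)$ is a conformal field theory of central charge $(c,c)$
in the sense of Segal.
\end{theo}
\pf For connected $\Sigma$ with boundary, put
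$Z(\Sigma,t\zeta_\pi)=|t|^{c/4}Z_\pi$. This is well defined by
Proposition \ref{independent}. Let $D$ be a coordinate disc in
$\Sigma$. A presentation of $\Sigma\setminus D$ is also one of
$\Sigma$. Hence $Z(\Sigma,\zeta)$ is obtained from $Z(\Sigma\setminus
D,\zeta)$ by inserting $\one$, where the two lines $\lambda$ are
identified by propagation of vacua.

We take this as the definition when $\Sigma$ is closed. Two disjoint
discs give the same value, as one sees by removing both. Any two discs
are joined by a chain in which consecutive discs are disjoint. So the
value does not depend on $D$. We extend $Z$ multiplicatively to
disconnected surfaces.

Properties 1, 2 and 5 follow from the construction, Theorem
\ref{sewing} and Condition 2. For Property 3, choose presentations of
the components of $\Sigma$, each with an extra disc. Together with the
sewn circle they give presentations for $\check\Sigma$, and the
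contractions can be taken in any order. For Property 4, a local real
analytic trivialization of the family gives cutting curves that vary
real analytically, and the extra discs can be chosen to vary
holomorphically. As in Lemma \ref{motion}, both $Z_\pi$ and
$\zeta_\pi$ are then real analytic. \epfv

Applying the theorem to the algebra (\ref{diagonal}) of Huang and
Kong, we obtain:

\begin{corol}\label{rcft}
Every strongly rational vertex operator algebra $V$ gives a conformal
field theory in the sense of Segal. Its state space is a Hilbert space
completion of $\bigoplus_SS\otimes S'$, where $S$ runs over the
irreducible $V$-modules. In particular, this holds for the
Wess--Zumino--Witten models at positive integral level and for all
Virasoro minimal models, unitary or not.
\end{corol}

\begin{thebibliography}{GKRV}

\bibitem[B]{B} G. Buhl, A spanning set for VOA modules, {\it
J. Algebra} {\bf 254} (2002), 125--151.

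\bibitem[DGT]{DGT} C. Damiolini, A. Gibney and N. Tarasca, On
factorization and vector bundles of conformal blocks from vertex
algebras, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 57} (2024).

\bibitem[FB]{FB} E. Frenkel and D. Ben-Zvi, {\it Vertex Algebras and
Algebraic Curves}, second edition, Amer. Math. Soc., 2004.

\bibitem[GN]{GN} M. Gaberdiel and A. Neitzke, Rationality,
quasirationality and finite $W$-algebras, {\it Comm. Math. Phys.} {\bf
238} (2003), 305--331.

\bibitem[G]{G} B. Gui, Convergence of sewing conformal blocks, {\it
Commun. Contemp. Math.} {\bf 26} (2024).

\bibitem[GZ]{GZ} B. Gui and H. Zhang, Analytic conformal blocks of
$C_2$-cofinite vertex operator algebras II: Convergence of sewing and
higher genus pseudo-$q$-traces, preprint, 2024.

\bibitem[GKRV]{GKRV} C. Guillarmou, A. Kupiainen, R. Rhodes and
V. Vargas, Segal's axioms and bootstrap for Liouville theory,
arXiv:2112.14859.

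\bibitem[Ha]{Ha} A. Hatcher, Pants decompositions of surfaces,
arXiv:math/9906084.

\bibitem[HT]{HT} A. Hatcher and W. Thurston, A presentation for the
mapping class group of a closed orientable surface, {\it Topology}
{\bf 19} (1980), 221--237.

\bibitem[H1]{H1} Y.-Z. Huang, {\it Two-Dimensional Conformal Geometry
and Vertex Operator Algebras}, Birkh\"auser, 1997.

\bibitem[H2]{H2} Y.-Z. Huang, A functional-analytic theory of vertex
(operator) algebras, I and II, {\it Comm. Math. Phys.} {\bf 204}
(1999), 61--84, and {\bf 242} (2003), 425--444.

\bibitem[H3]{H3} Y.-Z. Huang, Differential equations and intertwining
operators, {\it Commun. Contemp. Math.} {\bf 7} (2005), 375--400.

\bibitem[H4]{H4} Y.-Z. Huang, Some open problems in mathematical
two-dimensional conformal field theory, arXiv:1606.04493.

\bibitem[HK1]{HK1} Y.-Z. Huang and L. Kong, Full field algebras, {\it
Comm. Math. Phys.} {\bf 272} (2007), 345--396.

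\bibitem[HK2]{HK2} Y.-Z. Huang and L. Kong, Modular invariance for
conformal full field algebras, {\it Trans. Amer. Math. Soc.} {\bf 362}
(2010), 3027--3067.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic
tensor category theory, VI: Expansion condition, associativity of
logarithmic intertwining operators, and the associativity
isomorphisms, arXiv:1012.4202.

\bibitem[M]{M} M. Miyamoto, Modular invariance of vertex operator
algebras satisfying $C_2$-cofiniteness, {\it Duke Math. J.} {\bf 122}
(2004), 51--91.

\bibitem[MS]{MS} G. Moore and N. Seiberg, Classical and quantum
conformal field theory, {\it Comm. Math. Phys.} {\bf 123} (1989),
177--254.

\bibitem[P]{P} H. Posthuma, The Heisenberg group and conformal field
theory, {\it Q. J. Math.} {\bf 63} (2012), 423--465.

\bibitem[Se]{Se} G. Segal, The definition of conformal field theory,
in {\it Topology, Geometry and Quantum Field Theory}, London
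Math. Soc. Lecture Note Ser. {\bf 308}, Cambridge Univ. Press, 2004,
421--577.

\bibitem[So]{So} H. Sonoda, Sewing conformal field theories II, {\it
Nuclear Phys. B} {\bf 311} (1988), 417--432.

\bibitem[T]{T} J. Tener, Construction of the unitary free fermion
Segal CFT, {\it Comm. Math. Phys.} {\bf 355} (2017), 463--518.

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex
operator algebras, {\it J. Amer. Math. Soc.} {\bf 9} (1996), 237--302.

\end{thebibliography}

\end{document}
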